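\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Mul}{Mul}

\begin{document}
\title{Defining $\mathbb Z$ in the unit groups of division algebras}
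\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central simple algebra of degree at least $3$ over a number
field $K$, split at some archimedean place. We show that every arithmetic
subgroup of $\mathrm{SL}_1(D)$ interprets the ring of integers, and that
Hilbert's tenth problem over $K$ reduces to solving equations in this group.
For a division algebra these are cocompact lattices, without root subgroups;
the proof does not use the congruence subgroup property.

It follows that all these groups have undecidable and unstable theories and,
given the recent solution of Hilbert's tenth problem over $\mathbb Q$, that
the solvability of equations is undecidable in every lattice of inner type in
$\mathrm{PSL}_n(\mathbb R)$, $n\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

An order $\OO$ in a central simple algebra $D$ over a number field $K$ gives
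rise to a lattice in a semisimple Lie group, namely the group $\OO^1$ of its
elements of reduced norm $1$. The basic example is $\mathrm{SL}_n(\fo)$, where
$\fo$ is the ring of integers of $K$. For $n\geq3$, Segal and Tent \cite{ST}
show that this group is bi-interpretable with $\fo$: the ring lives on a root
subgroup, which can be recovered from a double centralizer. If $D$ is a
division algebra then $\OO^1$ is cocompact and has no unipotent elements. If
also the degree is prime, every proper connected $K$-subgroup of
$\mathrm{SL}_1(D)$ is a torus, and every non-central element of $\OO^1$ has an
abelian centralizer. We show that arithmetic can be found in these groups all
the same.

Our standing assumptions are as follows. The algebra $D$ has degree $n\geq3$
and is split at some archimedean place of $K$; the second condition is
automatic unless $n$ is even and $K$ is totally real. We write $Z$ for either
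$1$ or $K^\times$, and $\Gamma$ is \emph{any finitely generated subgroup of
$D^\times/Z$ that contains the image of a subgroup of finite index in
$\OO^1$}. This covers $\OO^1$, the unit group $\OO^\times$, and all
$S$-arithmetic subgroups of $\mathrm{SL}_1(D)$ and $\mathrm{PGL}_1(D)$,
whether or not they are congruence subgroups.

The \emph{Diophantine problem} for $\Gamma$ asks for an algorithm that decides
whether a finite system of equations with constants from $\Gamma$ has a
solution in $\Gamma$.

\begin{theorem}\label{main}
\emph{(i)} The ring $\Z$ is interpretable in $\Gamma$, with parameters.

\emph{(ii)} Hilbert's tenth problem over $K$ reduces to the Diophantine
problem for $\Gamma$.
\end{theorem}

\begin{corollary}\label{theory}
The first-order theory of $\Gamma$ is undecidable and unstable.
\end{corollary}

Hilbert's tenth problem over $\Q$ has recently been shown to be unsolvable
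\cite{OAI}, and Bhargava and Burungale \cite{BB} prove that $\Z$ is
Diophantine in $\Q$. So we have (see \S\ref{apps}):

\begin{corollary}\label{rational}
If $K=\Q$ then the Diophantine problem for $\Gamma$ is undecidable. In
particular it is undecidable for every lattice of inner type in
$\mathrm{PSL}_n(\mathbb R)$, $n\geq3$.
\end{corollary}

Here `of inner type' means commensurable, up to conjugacy, with the image of
some $\OO^1$. The same conclusion follows for any $K$ over which Hilbert's
tenth problem is unsolvable; on that question see \cite{PV} and \cite{NF}. The
preprints \cite{OAI} and \cite{BB} are used only in Corollaries \ref{rational}
and \ref{re}.

The study of such questions goes back to Mal'cev. For isotropic groups over
fields see \cite{KRT}, and for Chevalley groups over rings see \cite{ST} and
\cite{BG}; the Diophantine problem for the latter is treated in \cite{MS} and
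\cite{BMP}. The closest earlier work is that of Avni and Meiri \cite{AM}, which
continues \cite{ALM}. They conjecture that every irreducible lattice of higher
rank is bi-interpretable with $\Z$, and prove this for centreless congruence
subgroups of isotropic groups and of certain spin groups in at least nine
variables. Their method rests on effective forms of arguments from the
congruence subgroup problem, and these are not available for division algebras
(cf.\ \cite{Ra}). We have not found in the literature any result on the
decidability of the theory of $\OO^1$ for a division algebra of prime degree
$n\geq3$.

The assumption $n\geq3$ cannot simply be dropped. For $n=2$ the group $\OO^1$
may be hyperbolic; its Diophantine problem is then decidable \cite{DG}, and
its torsion-free subgroups of finite index are stable \cite{Se}.

Both parts of Theorem \ref{main} come from one structural result, which says
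that \emph{a maximal torus can take the place of a root subgroup}. A subset of
$\Gamma^k$ is called \emph{Diophantine} if it is defined by a positive
existential formula with parameters. For a finite extension $L$ of $K$ we
regard $\PP(L)=L^\times/K^\times$ as a projective space over $K$.

\begin{theorem}\label{torus}
There is a subfield $L$ of $D$, of degree $n$ over $K$, such that the group
$C=\Gamma\cap(L^\times/Z)$ has the following properties.

\emph{(i)} $C$ is the centralizer of an element of $\Gamma$, and its image in
$\PP(L)$ is Zariski dense.

\emph{(ii)} If $k\geq0$ and $\mathcal R\subseteq\PP(L)^k$ is Diophantine over
$K$, then the inverse image of $\mathcal R$ in $C^k$ is Diophantine in
$\Gamma$. A definition for it can be computed from one for $\mathcal R$.
\end{theorem}

\begin{corollary}\label{re}
If $K=\Q$ and $Z=K^\times$, the subsets of $C^k$ that are Diophantine in
$\Gamma$ are exactly the recursively enumerable ones.
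\end{corollary}

The proof uses a presentation of $D$ as a cyclic algebra, generated by $L$ and
an element $J$ with $J^n=z\in K$. In \S\ref{adj} we show that the relative
position of $L$ and its conjugate by $1-J$ can be recognized by conjugacy
conditions in $\Gamma$. The $L^\times$-conjugates of $1-J$ satisfy the
relations of a projective space; over finite fields these are the relations
behind the groups of Cartwright and Steger \cite{CS}. Most of this projective
space is not integral. However, any given finite part of it becomes integral
when $z$ is suitably divisible, and a positive existential formula needs only
a finite part (\S\ref{proj}). Such values of $z$ are produced by a sieve in
\S\ref{sieve}, which is independent of the other sections.

\medskip

\textbf{Remark.} We prove interpretability, and not bi-interpretability, so
the conjecture of \cite{AM} is not settled here for these groups. What is
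missing is a definition of the matrix entries of an arbitrary element of
$\Gamma$. Nor do we treat the unitary groups of division algebras.

\medskip

The facts we need about skew polynomials are collected in the Appendix.

\section{Adjacent tori and their definability}\label{adj}

Let $\OO_1,\ldots,\OO_h$ represent the conjugacy classes of maximal orders in
$D$. Fix a finite set $S$ of primes of $K$, containing those that divide $2n$,
such that for $\fp\notin S$ the algebra $D_\fp$ is split, the $\OO_i$ all have
the same completion at $\fp$, and every element of $\Gamma$ is represented by
a unit of this completion.

For a cyclic extension $L/K$ of degree $n$ with group $\langle\sigma\rangle$,
the cyclic algebra $(L,\sigma,z)$ is generated by $L$ and $J$, subject to
$Ja=\sigma(a)J$ and $J^n=z$. The next result is proved in \S\ref{sieve}.

\begin{proposition}\label{cyclic}
There exist a cyclic extension $L/K$ of degree $n$ with group
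$\langle\sigma\rangle$, in which some archimedean place splits completely, and
distinct primes $\fq,\fq'\notin S$, inert in $L$, with $\fq\fq'=\varpi\fo$
principal, such that the following holds. There is a sequence
\[
z_\nu=1-\varpi/\pi_\nu\qquad(\pi_\nu\in\fo\text{ prime to }\varpi)
\]
with $D\cong(L,\sigma,z_\nu)$ for all $\nu$, and $z_\nu\to0$ in $K_\fp$ for
every prime $\fp\nmid\varpi$.
\end{proposition}

We fix these data. Write the common completion of the $\OO_i$ at $\fq$ as
$\End(\Lambda)$, where $\Lambda$ is a lattice in $K_\fq^n$, and put
$\mathbb F=\fo/\fq$.

Choose $e\geq1$ such that $x^e$ has its image in $\Gamma$ whenever
$x\in\bigcup\OO_i^1$, and set
\[
U=\{x^e\mid x\in\fo_L^\times,\ \Nm_{L/K}(x)=1,\ x\equiv1\bmod\varpi^2\}.
\]
This group is $\sigma$-invariant, and it is Zariski dense in the norm-one torus
$T$ of $L/K$. Indeed, $U$ is cocompact in $T(K\otimes\mathbb R)$ by Dirichlet's
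theorem, and $T$ splits at some archimedean place $v$; a character that is
trivial on $U$ is therefore bounded on $T(K_v)$, hence trivial.

Write $t_i=\sigma^i(t)$ for $i\in\Z/n$. By density we may fix a finite set
$F\subseteq U$, consisting of generators of $L/K$, on which the distinct
characters among
\begin{equation}\label{chars}
t\longmapsto t_kt_{k+1}/t_{i+1}\qquad(i,k\in\Z/n)
\end{equation}
are linearly independent.

\subsection*{Vertices}

The group $D^\times$ acts transitively by conjugation on the $K$-embeddings
$\iota:L\to D$; we write the action as $g\cdot\iota$. A \emph{vertex} is an
embedding that is $\Gamma$-conjugate to one mapping $\fo+\varpi\fo_L$ into some
$\OO_i$. If $\iota$ is a vertex then $\iota(U)$ has its image in $\Gamma$.

By the Jordan--Zassenhaus theorem, the embeddings of a given order of $L$ in
$\OO_i$ form finitely many $\OO_i^\times$-orbits. As $\fo^\times\OO_i^1$ has
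finite index in $\OO_i^\times$, they meet only finitely many $\Gamma$-orbits.
This has two consequences.
\begin{enumerate}
\item There are finitely many $\Gamma$-orbits of vertices.
\item For $t\in F$, let $\mathcal K_t$ consist of the elements of $\Gamma$ that
are $\Gamma$-conjugate to the image of some element of $\bigcup\OO_i^1$ having
the same characteristic polynomial as $t$. Then $\mathcal K_t$ is a finite
union of conjugacy classes, so it is Diophantine.
\end{enumerate}
(Characteristic polynomials and traces in $D$ are the reduced ones.) By (1), a
variable ranging over vertices can be replaced by a variable $\gamma\in\Gamma$
and a finite disjunction over orbit representatives $\iota_0$. For $t\in U$ the
element $\iota(t)=\gamma\iota_0(t)\gamma^{-1}$ is then a word in $\gamma$. In
this sense we speak of Diophantine relations between vertices.

Since $\fq$ is inert, the $\iota(\fo_L)$-invariant lattices in $K_\fq^n$ are
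the scalar multiples of a single one. For $m=0,1,2$ we say that a vertex
$\iota$ has \emph{type $m$} if there is such a lattice
$\Lambda_\iota\subseteq\Lambda$ with $\Lambda/\Lambda_\iota\cong\mathbb F^m$.
This depends only on the $\Gamma$-orbit of $\iota$, and from now on we consider
only vertices that have one of these three types. For them
\begin{equation}\label{cong}
\iota(t)\equiv1\bmod\fq\End(\Lambda)\qquad(t\in U).
\end{equation}
An $n$th root of unity in $K$ that is congruent to $1$ modulo $\fq$ equals $1$.
So if $t\in F$ and $\iota(t)$, $\iota'(t)$ have the same image in $\Gamma$, then
$\iota=\iota'$. Thus equality of vertices is Diophantine.

The basic Diophantine relation is \emph{adjacency}:
\[
\iota\to\iota'\quad\Longleftrightarrow\quad
\iota(\sigma t)^{-1}\,\iota'(t\,\sigma t)\in\mathcal K_t
\ \text{ for every }t\in F.
\]

\subsection*{The meaning of adjacency}

Let $o$ be a vertex of type $0$, and identify $L$ with $o(L)$. Choose
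$j\in D^\times$ inducing $\sigma$ on $L$. Then $D=\bigoplus_{m\in\Z/n}Lj^m$. We
write $g_m$ for the component of $g$ in $Lj^m$, and put
\[
W=L+Lj.
\]
If $\iota=f\cdot o$ and $\iota'=fg\cdot o$, we call $g$ the \emph{relative
position} of $(\iota,\iota')$. It is well defined up to multiplication by
$L^\times$ on both sides, and $\iota(\sigma t)^{-1}\iota'(t\,\sigma t)$ is
conjugate in $D^\times$ to
\[
M_t(g)=t_1^{-1}\,g\,t_0t_1\,g^{-1}.
\]

\begin{lemma}\label{identity}
If $g\in W$ is invertible then $M_t(g)$ has the same characteristic polynomial
as $t$, for every $t\in L^\times$.
\end{lemma}

\begin{proof}
Say $g=a+bj$, so that $\Nrd(g)=\Nm_{L/K}(a)-(-1)^n\Nm_{L/K}(b)j^n$. For
$\lambda\in K$ we have
\[
(\lambda-M_t(g))\,g=(\lambda-t_0)a+(\lambda-t_2)bj,
\]
and the right-hand side has reduced norm $\Nm_{L/K}(\lambda-t)\Nrd(g)$.
\end{proof}

\begin{lemma}\label{support}
Suppose that $\iota\to\iota'$, with relative position $g$. Then for each
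$m\in\Z/n$ other than $0$ and $1$, either $g_m=0$ or $(g^{-1})_{-m}=0$.
\end{lemma}

\begin{proof}
For $t\in F$ the trace of $M_t(g)$ is $\zeta\sum t_i$, where $\zeta\in Z$ and
$\zeta^n=1$. By (\ref{cong}) we have $n\equiv\zeta n\bmod\fq$, so $\zeta=1$.

Split $D$ over $L$ so that $t$ becomes $\mathrm{diag}(t_i)$. A non-zero element
of $Lj^m$ then has non-zero entries exactly in the positions $(i,i+m)$, and the
trace condition reads
\[
\sum_{i,k}g_{ik}\,(g^{-1})_{ki}\,\frac{t_kt_{k+1}}{t_{i+1}}=\sum_it_i
\qquad(t\in F).
\]
If $k-i\neq0,1$ there is no cancellation in the character (\ref{chars}). As
$n\geq3$, this character then determines $(i,k)$, and it is not one of the
$t_l$. So its coefficient vanishes.
\end{proof}

The types allow us to choose between the two alternatives.

\begin{lemma}\label{inW}
Let $p$ and $q$ be vertices of types $1$ and $2$ respectively.

\emph{(i)} If $o\to p$ then $p=(1-J)\cdot o$ for a unique $J\in Lj$, and
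$J\neq0$.

\emph{(ii)} Suppose that $o\to p\to q$, and in case $n=3$ also that $q\to o$.
Then the relative position of $(p,q)$ lies in $W$.
\end{lemma}

\begin{proof}
Identify $\Lambda$ with the completion $\fo_{L,\fq}$. Then $\sigma$ acts on it
as an element of $L_\fq j$, and
$\End(\Lambda)=\bigoplus_m\fo_{L,\fq}\sigma^m$. For $g\in D^\times$, scale $g$
so that it lies in $\End(\Lambda)\smallsetminus\fq\End(\Lambda)$, and let
$\rho(g)$ be the rank of its reduction modulo $\fq$. An endomorphism of
$\fo_L/\fq\fo_L$ of rank one has the form
$x\mapsto\alpha\,\mathrm{Tr}(\beta x)=\sum_m\alpha\sigma^m(\beta)\sigma^m(x)$,
while a non-zero endomorphism $\alpha+\beta\sigma^{-1}$ has kernel of dimension
at most one. Hence
\begin{align}
\rho(g)=1\ &\Longrightarrow\ g_m\neq0\text{ for all }m,\label{full}\\
g\in L+Lj^{-1}\ &\Longrightarrow\ \rho(g)\geq n-1.\label{corank}
\end{align}

(i) Write $p=g\cdot o$. A multiple of $g\Lambda$ has colength one in $\Lambda$,
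so $\rho(g^{-1})=1$. By (\ref{full}) and Lemma \ref{support}, $g\in W$. Both
components of $g$ are non-zero, because $L^\times$ and $j$ fix $\Lambda$ up to
scalars. So $gL^\times$ contains exactly one element $1-J$, and $J\ne0$.

(ii) Write $p=(1-J)\cdot o$ and $q=f\cdot o$, and put $g=(1-J)^{-1}f$. If
$\Lambda_q\subseteq\Lambda_p$, the colength is one, and $g\in W$ as in (i).

Suppose not. Then $\Lambda_p+\Lambda_q=\Lambda$, so the quotients of
$\Lambda_q$ and $\Lambda_p$ by their intersection are $\mathbb F$ and
$\mathbb F^2$. Up to a scalar, the elementary divisors of $g$ are therefore
$\varpi^{-1},1,\ldots,1,\varpi,\varpi$. Thus $\rho(g)=1$ and $\rho(g^{-1})=2$.
By (\ref{full}) and Lemma \ref{support} we have $g^{-1}\in L+Lj^{-1}$, and
(\ref{corank}) forces $n=3$.

Now $q\to o$ and $\varpi\Lambda$ has colength one in $\Lambda_q$, so
$f^{-1}\in W$; say $f^{-1}=a+bJ$. The coefficient of $J$ in
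$g^{-1}=(a+bJ)(1-J)$ vanishes, whence $f^{-1}=a(1+J)$. Put $z=J^3$. Norms from
$L$ have $\fq$-adic valuation divisible by $3$, and so has $z$, since $D_\fq$
is split. The types of $p$ and $q$ show that the valuations of
$\Nrd(1-J)=1-z$ and $\Nrd(1+J)=1+z$ are not divisible by $3$. Therefore
$z\equiv1$ and $z\equiv-1\bmod\fq$, which is impossible as $\fq\nmid2$.
\end{proof}

\section{Interpreting a projective space}\label{proj}

Here we prove Theorem \ref{torus}. Given a vertex $o$ of type $0$, a
\emph{point} will mean a vertex $p$ of type $1$ with $o\to p$. For three points
we write $\Col(p_1,p_2,p_3)$ if there is a vertex $q$ of type $2$ such that
$p_i\to q$ for $i=1,2,3$, and such that $q\to o$ in case $n=3$. These are
Diophantine conditions.

We use the skew polynomials $b_v=v^{-1}(1-X)v$ and $f_\ell$ of the Appendix.
Given $0\neq J\in Lj$ with $1-J$ invertible, set $p=(1-J)\cdot o$ and
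\[
p_v=v^{-1}\cdot p=b_v(J)\cdot o\qquad(v\in\PP(L)).
\]
Since $b_v=1-(\sigma v/v)X$, the map $v\mapsto p_v$ is injective.

\begin{lemma}\label{sound}
Let $u,v\in\PP(L)$ be distinct. If $\Col(p_u,p_v,p')$ holds then $p'=p_w$ for
some $w$ on the line through $u$ and $v$.
\end{lemma}

\begin{proof}
By Lemma \ref{inW}(i), $p'=(1-aJ)\cdot o$ with $a\in L^\times$. Let
$f\cdot o$ be a vertex that witnesses $\Col$. By Lemma \ref{inW}(ii) there are
non-zero polynomials $k_1,k_2,k_3$ of degree at most $1$ such that
\[
b_uk_1,\qquad b_vk_2,\qquad(1-aX)k_3
\]
all take the value $f$ at $X=J$. Their degrees are less than $n$, so they are
equal. Hence $(1-aX)k_3$ annihilates the two-dimensional space $Ku+Kv$. The
kernel of $k_3$ has dimension at most one, so $1-aX$ annihilates some non-zero
$w\in Ku+Kv$. Then $1-aX=b_w$.
\end{proof}

\subsection*{Realizing finite configurations}

The embeddings $p_v$ are not usually vertices. The next result shows that any
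finite number of them can be, if $J$ is well chosen.

\begin{proposition}\label{complete}
There is a vertex $o$ of type $0$ with the following property. For every finite
set $V\subseteq\PP(L)$ there exists $J$ such that $p_v$ is a point for each
$v\in V$, and $\Col(p_u,p_v,p_w)$ holds whenever $u,v,w\in V$ are linearly
dependent.
\end{proposition}

\begin{proof}
It suffices to find $o$ and $J$ for a given $V$. For as $V$ runs through an
increasing sequence that exhausts $\PP(L)$, one $\Gamma$-orbit of vertices $o$
occurs infinitely often, and all the conditions are $\Gamma$-invariant.

Choose a finite set of lines $\ell$ such that each dependent triple in $V$ lies
on one of them, and write each $f_\ell$ as a product of two polynomials $b_v$.
Let $A$ be the finite set of coefficients $a=\sigma v/v$, where $v$ lies in $V$
or occurs in one of these products. Let $\Sigma$ be the set of primes of $K$ at
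which some $a\in A$ is not a unit. It contains no inert prime. For
$\fp\in\Sigma$ choose $0\neq\delta_\fp\in\fo_\fp$ with $\delta_\fp A$ integral
at $\fp$, and put $\delta_\fp=1$ for $\fp\notin\Sigma$.

Take $z=z_\nu$ in Proposition \ref{cyclic} with $|z|_\fp<|\delta_\fp|_\fp^n$
for all $\fp\in\Sigma$. An isomorphism $(L,\sigma,z)\cong D$ gives an embedding
$o$ and an element $J$. Note that $\Nrd(1-aJ)=1-z=\varpi/\pi_\nu$ for $a\in A$.
Consider the finitely many embeddings
\[
o,\qquad p_v\ \ (v\in V),\qquad q_\ell=f_\ell(J)\cdot o.
\]
We claim that at each prime $\fp$ they all map $\fo+\varpi\fo_L$ into a single
order of $D_\fp$.

\smallskip
\emph{Case 1}: $\fp\nmid\varpi$ and $|z|_\fp\leq1$. Then
$\fo_{L,\fp}[J/\delta_\fp]$ is an order, and it contains each $1-aJ$. As $1-z$
is a unit at $\fp$, these elements are units of the order. So it contains the
image of $\fo_L$ under each of our embeddings.

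\smallskip
\emph{Case 2}: $\fp\nmid\varpi$ and $|z|_\fp>1$. Then $\fp\notin\Sigma$. The
order $\fo_{L,\fp}[J^{-1}]$ is normalized by $aJ$ and has $1-(aJ)^{-1}$ as a
unit. So it is normalized by each $1-aJ$, with the same conclusion.

\smallskip
\emph{Case 3}: $\fp\mid\varpi$. Here $z$ is a unit and $1-z$ is a uniformizer.
Let $\Lambda'$ be an $\fo_L$-invariant lattice in $K_\fp^n$; then
$J\Lambda'=\Lambda'$. The lattices $b_v(J)\Lambda'$ and $f_\ell(J)\Lambda'$ lie
in $\Lambda'$, with colengths $1$ and $2$. Both contain $\varpi\Lambda'$, the
second by (\ref{divide}). They are invariant under $p_v(\fo_L)$ and
$q_\ell(\fo_L)$ respectively, so every embedding maps $\varpi\fo_L$ into
$\End(\Lambda')$.

\smallskip
For almost all $\fp$ the completion of $\OO_1$ will also serve. So there is a
maximal order of $D$ containing all the images of $\fo+\varpi\fo_L$, whose
completion at $\fq$ is the one in Case 3. After conjugating in $D^\times$ we
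may assume that it is one of the $\OO_i$. Then $o$, $p_v$ and $q_\ell$ are
vertices of types $0$, $1$ and $2$.

The relative position of $(o,p_v)$ lies in $W$. So does that of $(p_v,q_\ell)$
for $v\in\ell$, by (\ref{factor}), and that of $(q_\ell,o)$ when $n=3$, by
(\ref{divide}). For each such pair the elements
$\iota(\sigma t)^{-1}\iota'(t\,\sigma t)$ lie in $\OO_i^1$ and have their
images in $\Gamma$. By Lemma \ref{identity}, the pair is adjacent.
\end{proof}

Fix $o$ as in the proposition, and put $C=\Gamma\cap(L^\times/Z)$. This is the
stabilizer of $o$ in $\Gamma$, so by the remark after (\ref{cong}) it is the
centralizer of any $t\in F$. Its image $\overline C$ in $\PP(L)$ contains that
of $U$, and so is Zariski dense. This gives Theorem \ref{torus}(i).

\subsection*{Coordinates}

The next lemma is von Staudt's coordinatization, arranged so as to avoid
inequations. The device for removing them is modelled on R.~M.~Robinson's
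reduction of Hilbert's tenth problem over $\Q$ to homogeneous equations.

\begin{lemma}\label{staudt}
Let $\mathcal R\subseteq\PP(L)^k$ be Diophantine over $K$. One can compute a
positive existential formula in the collinearity relation of $\PP(L)$, with
constants from $\overline C$, that agrees with $\mathcal R$ on
$\overline C^{\,k}$.
\end{lemma}

\begin{proof}
In this proof `definable' refers to such formulae. Choose a projective frame
in $\overline C$, and use it to identify $\PP(L)$ with $\PP^{n-1}(K)$. Let
$K_0$ be the subfield of $K$ generated by the coordinate ratios of the points
of $\overline C$.

If $E$ is a definable subspace and $x\notin E$, then the span of $E$ and $x$
consists of the points collinear with $x$ and some point of $E$. So the span of
finitely many definable points is definable, as is the intersection of two such
spans. By the classical construction of the net generated by a frame, all
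points of $\PP^{n-1}(K_0)$ are definable. Every $K_0$-projectivity between two
$K_0$-lines is a product of perspectivities over $K_0$, so it is definable too.

\smallskip
\emph{Step 1: addition and multiplication.} Take affine coordinates in a
coordinate plane, and identify the first axis with $K\cup\{\infty\}$. The
vertical line through $(x,0)$ meets the horizontal line through $(0,y)$ in
$(x,y)$, and the line of slope $-1$ through this point meets the first axis in
$(x+y,0)$. The line through $(0,0)$ and $(1,y)$ meets the vertical line through
$(x,0)$ in $(x,xy)$, which projects horizontally to $(0,xy)$. For $x,y\in K$
these constructions only join distinct points and intersect distinct lines. So
there are definable relations $\Add$ and $\Mul$ on $K\cup\{\infty\}$ such that,
\emph{provided $x,y\in K$},
\[
\Add(x,y,w)\Leftrightarrow w=x+y,\qquad\Mul(x,y,w)\Leftrightarrow w=xy.
\]

\emph{Step 2: $K$ is definable in $K\cup\{\infty\}$.} Take two odd rational
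primes that split completely in $K$. Let $(a,b)$ be the quaternion algebra over
$\Q$ ramified exactly at these primes, and let $c\in\Z$ be a square at both of
them but not a square in $K$. Consider the equations
\begin{equation}\label{gadget}
\xi_2^2-c\xi_3^2=\xi_0^2,\qquad
a\xi_4^2+b\xi_5^2-ab\xi_6^2=\xi_1^2+a\xi_2^2 .
\end{equation}
Since $(a,b)$ does not split over $K$, every non-zero solution in $K^7$ has
$\xi_0\neq0$.

Conversely, let $\xi_0=1$ and $\xi_1\in K^\times$. By weak approximation we can
solve the first equation with $\xi_2$ very large at all places above the two
primes. At these places $\xi_1^2+a\xi_2^2$ is $a$ times a square, so it is not
a square. It is therefore the square of a pure quaternion over $K$. After
conjugating this quaternion we have a solution of (\ref{gadget}) with all
$\xi_i\neq0$.

Now let $\theta(x)$ assert the existence of $r_{ij}\in K\cup\{\infty\}$, for
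$0\leq i,j\leq6$, such that
\[
r_{10}=x,\qquad r_{ii}=1,\qquad r_{ji}=1/r_{ij},\qquad
\Mul(r_{ij},r_{jl},r_{il}),
\]
and such that for each $l$ the equations (\ref{gadget}), written out with
$\Add$ and $\Mul$, hold for $\xi_i=r_{il}$. Taking $r_{ij}=\xi_i/\xi_j$ shows
that $\theta(x)$ holds for $x\in K^\times$.

Suppose that $\theta(x)$ holds. The relation $r_{ij}\neq\infty$ on the indices
is total and transitive, so there is an $l$ with $r_{il}\in K$ for all $i$.
These elements form a genuine non-zero solution of (\ref{gadget}). Thus
$r_{0l}\neq0$, so $r_{l0}\in K$ and $x=r_{1l}r_{l0}\in K$. It follows that
`$x=0$ or $\theta(x)$' defines $K$.

\smallskip
\emph{Step 3.} Let $e_1,\ldots,e_n$ be the coordinate vectors. The point
$(1:x_2:\cdots:x_n)$ is the intersection, over $i\geq2$, of the hyperplanes
spanned by $e_1+x_ie_i$ and the $e_l$ with $l\neq1,i$. So each standard affine
chart has a definable graph. Hence every relation that has a Diophantine
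definition over $K$ with coefficients in $K_0$ is definable.

In general write $K=K_0(\alpha)$, and replace $\alpha$ in the definition of
$\mathcal R$ by an existentially quantified root of its minimal polynomial
over $K_0$. This replaces $\mathcal R$ by the union of its images under
$\mathrm{Aut}(K/K_0)$. That group fixes $\overline C$ pointwise, so the
intersection with $\overline C^{\,k}$ is unchanged.
\end{proof}

\medskip

\textbf{Proof of Theorem \ref{torus}(ii).} Choose $c_1,\ldots,c_n\in C$ whose
images span $\PP(L)$. For a point $p$ put $\Pi_1(p)=\{c_1^{-1}\cdot p\}$ and
\[
\Pi_m(p)=\{p'\mid\Col(p'',c_m^{-1}\cdot p,p')\text{ for some }
p''\in\Pi_{m-1}(p)\}.
\]
The relation $p'\in\Pi_n(p)$ is Diophantine. By Lemmas \ref{inW}(i) and
\ref{sound} and induction, every member of $\Pi_m(p)$ has the form $p_v$ with
$v$ in the span of $c_1,\ldots,c_m$.

Let $\varphi$ be the formula given by Lemma \ref{staudt}. Let $\varphi^*$
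assert that there is a point $p$ for which $\varphi$ holds when it is read as
follows: bound variables range over $\Pi_n(p)$, collinearity means $\Col$, and
a constant or free variable $c\in C$ stands for $c^{-1}\cdot p$. This is a
Diophantine condition on $C^k$.

Suppose that $\varphi^*$ holds for some tuple. The witnesses have the form
$p_v$, and by Lemma \ref{sound} the relation $\Col(p_u,p_v,p_w)$ implies that
$u,v,w$ are collinear. As $\varphi$ is positive, it holds in $\PP(L)$.

Suppose conversely that $\varphi$ holds. Let $V$ be a finite set containing
$1$, the given tuple, the constants, the $c_m$ and the witnesses. Enlarge it so
that, for each $m\geq2$, every $v\in V$ in the span of $c_1,\ldots,c_m$ is
collinear with $c_m$ and a member of $V$ in the span of $c_1,\ldots,c_{m-1}$.
Proposition \ref{complete} now supplies a point $p$ and witnesses $p_v$ for
$\varphi^*$.\qed

\section{Applications}\label{apps}

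\subsection*{Equations}

Take $k=0$ in Theorem \ref{torus}. From a polynomial equation over $K$ we can
compute finitely many systems of equations over $\Gamma$, one of which is
solvable if and only if the polynomial equation is. This proves Theorem
\ref{main}(ii).

Corollary \ref{rational} follows by \cite{OAI} or \cite{BB}. For its last
sentence, recall that a lattice commensurable with the image of $\OO^1$ is
finitely generated and lies in $D^\times/\Q^\times$.

By \cite{BB} and the Davis--Putnam--Robinson--Matiyasevich theorem, every
recursively enumerable subset of $\Q^m$ is Diophantine over $\Q$. Diophantine
subsets of $\Gamma^k$ are clearly recursively enumerable, so Corollary \ref{re}
follows from Theorem \ref{torus}.

\subsection*{Interpreting $\Z$ in $\Gamma$}

We now prove Theorem \ref{main}(i), for arbitrary $K$; Corollary \ref{theory}
is a standard consequence. We use a theorem of Park \cite{Pa}, extending one of
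Koenigsmann: \emph{the set $L\smallsetminus\fo_L$ is Diophantine in $L$}.

The map $c\mapsto\sigma(c)/c$ identifies $\overline C$ with a subgroup $M_1$ of
$L^\times$. By Theorem \ref{torus} and restriction of scalars, $M_1$ is
interpretable in $\Gamma$ together with all relations induced on it by
Diophantine relations over $L$, and hence with their negations. So
$M_1\cap\fo_L^\times$ is definable. A suitable power of it is a definable free
abelian group $M$, of finite positive rank. The subgroups
\[
H(t)=\{t'\in M\mid t'-1\in(t-1)\fo_L\}\qquad(t\in M)
\]
are uniformly definable, and $t\in H(t)$.

\begin{lemma}\label{cyc}
$M$ has a definable infinite cyclic subgroup.
\end{lemma}

\begin{proof}
Choose an even $w\geq2$ such that the image of the cyclotomic character of $L$
contains all units of $\widehat\Z$ that are congruent to $1$ modulo $w$. Fix
$1\neq u\in M$, and let $A$ be the intersection of all the groups $H(t)H(t')$
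that contain $u^w$. It is definable and infinite. It suffices to show that
$x\notin A$ whenever $x\in M$ is multiplicatively independent of $u$.

Let $l$ be a large prime, and put $L'=L(\mu_l)$ and $E=L'(M^{1/l})$. By Kummer
theory $\Gal(E/L')=\mathrm{Hom}(M,\mu_l)$. The group $\Gal(L'/L)$ acts on this
through a non-trivial character, so $E\cap L(\mu_\infty)=L'$. Choose
$\phi\in\mathrm{Hom}(M,\mu_l)$ with $\phi(u)=1\neq\phi(x)$. Let $\mathfrak P$
be a prime of $L'$ of degree one with Frobenius $\phi$, and let $s$ be its
norm.

Choose $g\equiv1+wl$ modulo a high power of $wl$, with $g\equiv2$ modulo each
prime that divides $s-1$ but not $wl$. By Chebotarev's theorem there is a
second prime $\mathfrak P'$ of degree one with Frobenius $\phi$, whose norm
$s'$ is congruent to $g$ modulo $s-1$. Then $\gcd(s-1,s'-1)$ divides $wl$. Put
\[
t=u^{(s-1)/l},\qquad t'=u^{(s'-1)/l}.
\]
Thus $u^w\in H(t)H(t')$. On the other hand $t\equiv\phi(u)=1\bmod\mathfrak P$.
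So all elements of $H(t)$ are congruent to $1$ modulo $\mathfrak P$, and
$H(t)\leq\ker\phi$. Likewise $H(t')\leq\ker\phi$, and so $x\notin H(t)H(t')$.
\end{proof}

Let $c$ generate such a subgroup. By Schinzel's theorem on primitive divisors
\cite{Sc}, for every large $a$ there is a prime of $L$ modulo which $c$ has
order exactly $a$. After replacing $c$ by a power, we therefore have
\[
c^b\in H(c^a)\iff a\mid b\qquad(a,b\in\Z).
\]
So $\Gamma$ interprets $\Z$ with addition, divisibility and the constant $1$.
Multiplication is then definable, as in \cite{Ro}: if $|a-1|>4$ then $a(a+1)$
is the only generator $m$ of $a\Z\cap(a+1)\Z$ such that $a-1$ divides $m-2$.
This completes the proof of Theorem \ref{main}.

\section{Cyclic presentations}\label{sieve}

It remains to prove Proposition \ref{cyclic}. We shall take
$z=(\pi-\varpi)/\pi$, and we need the uncontrolled prime factors of both $\pi$
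and $\pi-\varpi$ to split in $L$. For a single field $L$ this resembles the
twin prime problem. We avoid the difficulty by starting with many fields. As in
R\'enyi's theorem, $\pi$ can be chosen prime and $\pi-\varpi$ with boundedly
many prime factors, and then one of the fields will do.

\begin{lemma}\label{renyi}
There is a number $r=r(K,n)$ with the following property. Let
$L_1,\ldots,L_r$ be linearly disjoint cyclic extensions of $K$ of degree $n$.
Let $\varpi\in\fo$ be non-zero and totally positive, let $\fm\neq0$ be an ideal
divisible by $2\varpi$, and let $\beta\in\fo$ be prime to $\fm$. Let $R$ be a
set of real places that omits some archimedean place. Then there exist an index
$i$, a totally positive prime element $\pi\equiv\beta\bmod\fm$ and a unit
$\varepsilon\equiv1\bmod\fm$ such that

\emph{(a)} $\pi-\varepsilon\varpi$ is negative at every place in $R$;

\emph{(b)} with at most one exception, the primes $\fp\nmid\fm$ that divide
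$\pi-\varepsilon\varpi$ split completely in $L_i$.
\end{lemma}

\begin{proof}
Put $d=[K:\Q]$. Let $B_0(N)$ be the set of totally positive elements of $\fo$
all of whose conjugates have absolute value at most $N$. Put
$B=B_0(2N)\smallsetminus B_0(N)$ and $Y=|B|$, and let $P$ be the set of prime
elements in $B$. We use three facts, all recorded in \cite[\S2.1]{CHLPT}.
\begin{itemize}
\item A residue class modulo $\fa$ contains
$Y/\Nm\fa+O(1+(Y/\Nm\fa)^{1-1/d})$ elements of $B$.
\item $|P|\asymp Y/\log Y$.
\item (Hinz \cite{Hi}.) There exists $\vartheta=\vartheta(K)>0$ such that
\[
\sum_{\Nm\fa\leq Y^\vartheta}\ \max_{(\alpha,\fa)=1}
\Big|\#\{\pi\in P\mid\pi\equiv\alpha\bmod\fa\}-\frac{|P|}{\varphi(\fa)}\Big|
\ll\frac{Y}{\log^3Y}.
\]
\end{itemize}
The positive constants $\delta,\eta,c_1,c_2$ below \emph{depend only on $K$},
while $N$ tends to infinity with all other data fixed.

By Dirichlet's theorem there is a totally positive unit
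$\varepsilon\equiv1\bmod\fm$ such that $\varpi'=\varepsilon\varpi$ exceeds $2N$
at the places in $R$, and has all its conjugates $O(N)$. Then (a) holds for
every $\pi\in P$, and $|\Nm(\pi-\varpi')|=O(Y)$. Put
\[
Q=\frac{\Nm\fm}{\varphi(\fm)^2}\cdot\frac{Y}{\log^2Y}.
\]

\emph{A lower bound.} Let $P'$ be the set of $\pi\in P$ with
$\pi\equiv\beta\bmod\fm$ such that $\pi-\varpi'$ has no prime factor
$\fp\nmid\fm$ of norm less than $Y^\delta$. This is a sieve problem with
densities $1/(\Nm\fp-1)$, of dimension one uniformly in $\fm$. For
$\delta$ small enough, the fundamental lemma of the sieve \cite[Chapter 6]{FI}
and Hinz's theorem give
\[
|P'|\geq\frac{|P|}{2\varphi(\fm)}
\prod_{\fp\nmid\fm,\ \Nm\fp<Y^\delta}\Big(1-\frac1{\Nm\fp-1}\Big)
-O\Big(\frac Y{\log^3Y}\Big)\geq c_1Q,
\]
the last step by Mertens' theorem.

\emph{An upper bound.} Let $\fd$ be an ideal of norm at most $Y^{1-\delta/2}$,
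all of whose prime factors have norm at least $Y^\delta$. Put $\eta=\delta/8d$.
From the elements of $B$ that are congruent to $\beta$ modulo $\fm$ and to
$\varpi'$ modulo $\fd$, remove the two classes $0$ and $\varpi'$ modulo each
prime $\fp\nmid\fm$ of norm less than $Y^\eta$. Every $\pi\in P'$ with
$\fd\mid\pi-\varpi'$ survives, apart from $O(Y^{2\eta})$ prime elements of norm
less than $Y^\eta$. In Selberg's sieve \cite[Chapter 7]{FI} the main term is
\[
\ll_K\frac{Y}{\Nm\fm\,\Nm\fd}
\prod_{\fp\nmid\fm,\ \Nm\fp<Y^\eta}\Big(1-\frac2{\Nm\fp}\Big)
\ll_K\frac Q{\Nm\fd},
\]
and the error term is $O(Y^{3\eta}(Y/\Nm\fd)^{1-1/d})=O(Y^{1-\eta}/\Nm\fd)$.
Hence
\begin{equation}\label{upper}
\#\{\pi\in P'\mid\pi\equiv\varpi'\bmod\fd\}\leq c_2Q/\Nm\fd .
\end{equation}

\emph{Conclusion.} Call $\pi\in P'$ \emph{bad} if (b) fails for every $i$. For
a bad $\pi$, write the part of $\pi-\varpi'$ that is prime to $\fm$ as a
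product of primes $\fp_0\fp_1\cdots\fp_k$. Then $1\leq k\leq1/\delta$, the ideal
$\fd=\fp_1\cdots\fp_k$ has norm at most $Y^{1-\delta/2}$, and for each $i$ at
least one of $\fp_1,\ldots,\fp_k$ has non-trivial Frobenius in $L_i$. Among all
$k$-tuples in $\Gal(L_1\cdots L_r/K)\cong(\Z/n)^r$, the proportion with this
last property is $(1-n^{-k})^r$. By Chebotarev's theorem, the sum of
$1/\Nm\fp$ over the primes with a given Frobenius and
$Y^\delta\leq\Nm\fp\leq Y$ tends to $n^{-r}\log(1/\delta)$. So by (\ref{upper})
the number of bad $\pi$ is at most
\[
c_2Q\Big(\sum_{1\leq k\leq1/\delta}(1-n^{-k})^r\log^k(1/\delta)+o(1)\Big).
\]
If $r$ is large in terms of $K$ and $n$, this is less than $c_1Q$.
\end{proof}

\medskip

\textbf{Proof of Proposition \ref{cyclic}.} For a character
$\chi:\Gal(\overline K/K)\to\frac1n\Z/\Z$ and $a\in K^\times$, let $(\chi,a)$
be the corresponding Brauer class. By the Grunwald--Wang theorem
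\cite[Chapter X]{AT} there is such a character $\chi_0$ whose local order
equals the local index of $D$ at every archimedean place and at every prime
where $D$ ramifies.

Choose distinct large rational primes $l_1,\ldots,l_r\equiv1\bmod2n$, modulo
which every rational prime below a ramified prime of $D$ is an $n$th power. Let
$\psi_i$ be the restriction to $K$ of a character of order $n$ of
$\Gal(\Q(\mu_{l_i})/\Q)$, and put $\chi_i=\chi_0+\psi_i$. Then $\chi_i$ agrees
locally with $\chi_0$ at all the places just mentioned. It cuts out a cyclic
field $L_i$ of degree $n$, which is totally ramified above $l_i$, where the
other fields are unramified. So the $L_i$ are linearly disjoint. An archimedean
place that splits $D$ splits completely in each $L_i$.

Let $\ff$ be an ideal divisible by the finite parts of the conductors of the
$L_i$ and by the ramified primes of $D$. Choose a prime $\fq\notin S$, not
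dividing $\ff$, that is inert in every $L_i$. Choose $\fq'\notin S\cup\{\fq\}$
in the inverse narrow ray class modulo $\ff$. Then $\fq'$ is also inert in
every $L_i$, and $\fq\fq'$ has a totally positive generator
$\varpi\equiv1\bmod\ff$.

Now let $\nu\geq1$, and let $\Sigma$ consist of the primes dividing $2\ff$ and
all primes $\fp\nmid\varpi$ of norm at most $\nu$. For $\fp\in\Sigma$ choose
$0\neq c_\fp\in\ff\fp^\nu\fo_\fp$ such that $(\chi_i,c_\fp)$ is the class of
$D_\fp$ for every $i$. This is possible: if $D_\fp$ is split we take an $n$th
power, and otherwise all the $\chi_i$ agree at $\fp$ with $\chi_0$, which has
the right order. For a large exponent $s$ put
\[
\fm=\varpi\prod_{\fp\in\Sigma}\fp^s,\qquad\beta\equiv1\bmod\varpi,\qquad
\beta\equiv\varpi+c_\fp\bmod\fp^s\quad(\fp\in\Sigma).
\]
Apply Lemma \ref{renyi}, taking for $R$ the set of real places where $D$
ramifies. If $s$ is large enough then $(\pi-\varepsilon\varpi)/c_\fp$ is the
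$n$th power of a unit, for each $\fp\in\Sigma$.

Since $\pi$ is totally positive and $\pi\equiv1\bmod\ff$, the class
$(\chi_i,\pi)$ is trivial at every place other than $\pi\fo$. The class
$(\chi_i,\pi-\varepsilon\varpi)$ agrees with that of $D$ at the archimedean
places by (a), on $\Sigma$ by the choice of $c_\fp$, at $\fq$ and $\fq'$
because $\pi-\varepsilon\varpi$ is a unit there, and at all but at most one of
the other primes by (b). The local invariants of a Brauer class add up to
zero, so in both cases the exceptional place may be ignored. Therefore
\[
z=\frac{\pi-\varepsilon\varpi}{\pi}=1-\frac{\varpi}{\varepsilon^{-1}\pi}
\]
satisfies $(\chi_i,z)=[D]$, and $z\in\fp^\nu\fo_\fp$ for all $\fp\in\Sigma$.

Some index $i$ occurs for infinitely many $\nu$. We take $L=L_i$, let $\sigma$
be given by $\chi_i(\sigma)=1/n$, and pass to that subsequence.\qed

\section{Appendix}

The following facts go back to Ore \cite{Or}. Let $L[X;\sigma]$ be the skew
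polynomial ring in which $Xa=\sigma(a)X$ for $a\in L$. It acts $K$-linearly on
$L$ from the right, by
\[
v*a=va,\qquad v*X=\sigma^{-1}(v).
\]
For $v\in L^\times$ the polynomial
\[
b_v=v^{-1}(1-X)v=1-(\sigma v/v)X
\]
has kernel $Kv$. Any polynomial can be written as $f=b_vk+a$ with $a\in L$, and
then $v*f=va$. So \emph{$f$ annihilates $v$ if and only if $b_v$ is a left
factor of $f$}. By induction, the kernel of a non-zero $f$ has dimension at
most $\deg f$ over $K$.

Let $\ell$ be a line in $\PP(L)$, spanned by $u$ and $u'$. The polynomial
\[
f_\ell=b_u\,b_{u'*b_u}
\]
has degree $2$ and annihilates $u$ and $u'$. Hence
\begin{equation}\label{factor}
f_\ell\in b_v\,(L+LX)\qquad\text{for every }v\in\ell.
\end{equation}
Finally, $1-X^n$ annihilates all of $L$. Its remainder on left division by
$f_\ell$ has degree at most $1$ and annihilates $u$ and $u'$, so it is zero:
\begin{equation}\label{divide}
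1-X^n=f_\ell\,k_\ell,\qquad\deg k_\ell=n-2.
\end{equation}
At a prime that is inert in $L$, every $\sigma v/v$ is a unit. So at such a
prime $f_\ell$ has integral coefficients and its leading coefficient is a unit,
and it follows that $k_\ell$ has integral coefficients too.

\end{document}
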